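\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\var}{\mathsf{v}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Scattering for the $3$D Zakharov system]{Small energy scattering for the three dimensional Zakharov system without angular regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{35Q55, 35B40}
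\keywords{Zakharov system; scattering; energy space; angular regularity}

\begin{abstract}
We prove that every small solution of the Zakharov system in $\R\times\R^3$ scatters in the energy space. No symmetry, angular regularity, spatial decay or extra condition at low frequency is assumed. The main tools are a dispersive estimate for Schr\"odinger waves crossing a light cone, and a bound for the second iterate with a low frequency wave potential. They give a perturbation theory which loses only iterated logarithms of time, and this loss is removed by selecting suitable time intervals.
\end{abstract}

\maketitle

\section{Introduction}
We study the long time behavior of solutions to the Zakharov system
\[
i\partial_t u+\Delta u=nu,\qquad \partial_t^2n-\Delta n=\Delta|u|^2,\qquad (t,x)\in\R\times\R^3,
\]
where $u$ is complex-valued, $n$ is real-valued, and the sound speed is scaled to $1$. With $D=|\nabla|$ and $N=n+iD^{-1}\partial_tn$, the Cauchy problem reads
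\begin{equation}\label{Z}
\begin{cases}
i\partial_tu+\Delta u=(\re N)u,\qquad i\partial_tN-DN=D|u|^2,\\
(u,N)(0)=(u_0,N_0).
\end{cases}
\end{equation}
The mass $\int|u|^2$ and the energy $\int(|\nabla u|^2+\frac12|N|^2+n|u|^2)$ are conserved, so the energy space is $H^1(\R^3)\times L^2(\R^3)$. Small data in this space have global solutions, which stay small, depend continuously on the data and preserve higher regularity \cite{BC,GTV}. The question addressed here is whether they scatter.

Guo and Nakanishi \cite{GN} proved scattering for small radial data, and this was extended to radial data below the ground state in \cite{GNW}. Hani, Pusateri, and Shatah \cite{HPS} treated small, smooth and localized data. Guo, Lee, Nakanishi, and Wang \cite{GLNW} replaced radial symmetry by one angular derivative, and Guo \cite{Guo} lowered its order to any number above $3/4$. Spitz \cite{Sp} solved the final-state problem for randomized data. In dimensions $d\ge4$ no angular regularity is needed \cite{BGHN,CHN,CN}. In three dimensions, scattering for general small data in the energy space has remained open, as recalled recently in \cite{GN26}.

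Angular regularity is used to control collinear interactions, for which the characteristic hypersurfaces are not transversal. Hirayama, Kinoshita, and Okamoto \cite{HKO} quantified this mechanism for the two dimensional Schr\"odinger equation with nonlinearity $|u|^2$, and they showed that there the angular regularity is necessary. We prove that for \eqref{Z} it can be removed completely.

\begin{thm}\label{thm1}
There exists $\varepsilon>0$ with the following property. If $\|u_0\|_{H^1}+\|N_0\|_{L^2}\le\varepsilon$, then there are $(u_\pm,N_\pm)\in H^1\times L^2$ such that the solution of \eqref{Z} satisfies
\[
\lim_{t\to\pm\infty}\bigl(\|u(t)-e^{it\Delta}u_\pm\|_{H^1}+\|N(t)-e^{-itD}N_\pm\|_{L^2}\bigr)=0.
\]
\end{thm}

\begin{rem}
The proof is not a global contraction argument. We do not obtain a global space-time bound or continuity of the scattering map.
\end{rem}

The proof has three ingredients. The first is the observation that a spherical wave changes a Schr\"odinger wave by only $O(1/t)$ after time $t$, although its amplitude is not integrable in time. This makes interactions on different time intervals almost orthogonal. It leads to a trilinear estimate in spaces of finite $p$-variation, with a constant which grows as the wave frequency tends to zero.

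The second ingredient deals with these low frequencies. Near the sound speed, a low frequency wave can drive $u$ along a path as rough as Brownian motion. As in the theory of rough paths \cite{Ly}, we therefore estimate the second iterate directly. We do so by pairing each of its two wave factors with the Schr\"odinger wave at the \emph{other} vertex. It follows that a free wave of size $\varepsilon$ is a perturbation for a time $T$ as long as
\[
\varepsilon^2\,\log\log T\,\log\log\log T\ll1 .
\]

The third ingredient is a choice of times. On a doubly exponential sequence of intervals $[T_k,T_k^L]$, the effective sizes $\varepsilon_k$ of the free wave are square summable. Since $\sum(k\log k)^{-1}=\infty$, the above condition holds on infinitely many of them. These intervals are so long that everything produced earlier disperses for good.

Several tools come from earlier work. The function spaces are those of \cite{KT,HHK}, and the way we sum over time intervals goes back to Young \cite{Yo}. The free wave is treated as a potential as in \cite{CHN}, and we use a simple version of the normal form of \cite{GN}. Lemma \ref{lem:two} is related to the bilinear identities of \cite{OT,PV}. The use of Bessel functions and $A_2$ weights in Lemma \ref{lem:cone} is in the spirit of \cite{Co}. For a different recent approach to quadratic equations in three dimensions, through trilinear restriction estimates, see \cite{BBC}.

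In Section 2 we state the key estimates and deduce Theorem \ref{thm1}. Section 3 contains the estimates for free waves. The trilinear estimate is proved in Section 4, the second iterate is studied in Section 5, and the linear estimate is proved in Section 6.

\section{Notation and Preliminaries}
The letters $\mu,\lambda$ denote numbers in $2^{\Z}$, and $f_\mu=P_\mu f$, $f_{\le\mu}=P_{\le\mu}f$ are smooth Littlewood--Paley pieces. We fix absolute constants $0<c_0\ll c_1\ll1$, small enough for Section 5. Let $P$ be the projection $P_{\le\mu}$ with $\mu\sim c_0$ and symbol supported in $\{|\eta|\le c_0\}$. A \emph{bump} on an interval $J$ is a smooth function supported in $J$ with $|\phi^{(k)}|\lesssim_k|J|^{-k}$. The symbol $\|\cdot\|$ stands for the $L^2$ norm, the operator norm on $L^2$, or the following norm.

A \emph{free wave} is a complex solution of $\partial_t^2n=\Delta n$ with
$\|n\|^2=\|n(t)\|_{L^2}^2+\|D^{-1}\partial_tn(t)\|_{L^2}^2<\infty$.
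Free waves form a Hilbert space $\cH$. We put
\[
H_n(t)=e^{-it\Delta}n(t)e^{it\Delta},\qquad A_n(\phi)=\int\phi(t)H_n(t)\,dt,\qquad A_n(I)=A_n(\mathbf 1_I),
\]
and $\var_n(I)=\sup\sum_j\|A_n(J_j)\|^2$, where the supremum is over finite families of disjoint intervals $J_j\subset I$.

\subsection{Function spaces}
Let $V^p(I)$ be the space of right-continuous $L^2$-valued functions on $I$, normed by the supremum plus the $p$-variation. Put $V^p_S=e^{it\Delta}V^p$ and $V^p_W=e^{-itD}V^p$, and write $V^p_SH^s=\langle\nabla\rangle^{-s}V^p_S$.

An \emph{$M$-step function} is constant on each of at most $M$ disjoint intervals, vanishes elsewhere, and has norm at most $1$ at each time. By \cite{KT,HHK}, if $\|v\|_{V^p}\le1$ then
\begin{equation}\label{atoms}
v=C\sum_{l\ge0}2^{-l}v_l,\qquad v_l\text{ a $C2^{lp}$-step function}.
\end{equation}
In particular, the Strichartz estimates with time exponent larger than $p$ hold in $V^p_S$ and $V^p_W$. We define
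\[
\|F\|_{*}=\sup_{\|v\|_{V_S^p(I)}\le1}\Bigl|\int_I\!\int F\bar v\,dxdt\Bigr|,\qquad \|n\|_{Y(I)}=\sup_{\|u\|_{V^p_S(I)}\le1}\|nu\|_* .
\]
Note that $\|n\|_{Y(I)}\le\|n\|_{L^1(I;L^\infty)}$. We also need a discrete version of \eqref{atoms}.

\begin{lem}\label{lem:stop}
Split $\{1,\dots,M\}$ into blocks of consecutive integers. Let $u_j\in L^2$ satisfy $\sum_{i\le m}\|u_{k_i}-u_{j_i}\|\le bm^{1/2}$ whenever $j_1<k_1\le j_2<\dots<k_m$ and $j_i,k_i$ lie in a common block. Let $u_j^*$ be the first vector of the block containing $j$. Then $u-u^*$ is a sum of $O(\log2M)$ sequences of the form $Cbm^{-1/2}v$, where $v$ is an $m$-step sequence and each step lies in one block.
\end{lem}
\begin{proof}
For $l\ge0$, define $u^{(l)}$ by starting each block with the value $u^*$, and resetting the value to $u_j$ whenever their distance exceeds $b2^{-l/2}$. There are at most $2^l$ resets in all, and $u^{(0)}=u^*$. Telescope up to the first $l$ with $2^l\ge M$.
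\end{proof}

\subsection{Key estimates}
\begin{prop}\label{prop:tri}
There are $\delta\in(0,1/200)$ and $p\in(2,2.01)$ such that the following estimates hold, with $\delta'=\delta/100$.

\textup{(i)} If $\widehat u$ or $\widehat v$ is supported in $\{|\xi|\gtrsim\lambda\}$, where $\lambda=0$ is allowed, then
\[
\Bigl|\int_I\!\int N_\mu u\bar v\,dxdt\Bigr|\lesssim\min(1,\mu)^{-\frac12+\delta}\max(1,\mu,\lambda)^{-\delta}\|N_\mu\|_{V^p_W}\|u\|_{V^p_S}\|v\|_{V^p_S}.
\]

\textup{(ii)} For $n\in\cH$,
\[
\|n_\mu\|_{Y(I)}\lesssim\bigl(\min(1,\mu)^{-\frac12}\|n_\mu\|\bigr)^{1-\delta}\sup_{J\subset I}\|A_{n_\mu}(J)\|^\delta .
\]

\textup{(iii)} For $n\in\cH$, $\mu\le1$ and disjoint intervals $I_1,\dots,I_M$,
\[
\sum_j\|n_\mu\|_{Y(I_j)}\lesssim\mu^{-\delta'}M^{\frac23}\|n_\mu\|.
\]
\end{prop}

\begin{prop}\label{prop:disp}
If $n(t)=\cos((t-t')D)\varphi$ with $\varphi\in L^1\cap L^2$, then $\|A_n(J)\|\lesssim\|\varphi\|_{L^1}/\dist(t',J)$.
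\end{prop}

Fix $q\in(2,p)$. For large $T$ we write $\cL=\log T$ and $\ell=\log\log T$.

\begin{prop}\label{prop:lin}
There are $c,C_0>0$ such that the following holds for all large $T$. Let $|I|\le T$, and let $n_1,n_2$ be real free waves with frequencies in $\{|\eta|\le c_0\}$ such that
\[
\|n_1\|^2\,\ell\log\ell\le c,\qquad \|n_2\|\le1,\qquad \var_{n_2}(I)\le e^{-\sqrt{\cL}}.
\]
Then, for $V=n_1+n_2$, all $L^2$ solutions of $i\partial_tw+\Delta w=Vw$ satisfy
\begin{equation}\label{adm}
\|w\|_{V^q_S(I)}\le C_0\|w\|_{L^\infty L^2}.
\end{equation}
\end{prop}

A real bounded potential $V$ with the property \eqref{adm} is called \emph{admissible} on $I$.

\subsection{Proof of Theorem \ref{thm1}}
By time reversal we only consider $t\to+\infty$. By conservation we may assume $\sup_t\|(u,N)(t)\|_{H^1\times L^2}\le\varepsilon_0\ll1$. In this subsection $n=\re N$, and
\[
z=(z_1,z_2)=(e^{-it\Delta}u,\,e^{itD}N).
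\]
Let $\cS(I)$ be the least $S$ such that $\|u\|_{V^p_SH^1(I)}\le S$ and
\[
\|P_\mu(z_2-z_2(\inf I))\|_{V^p(I)}\le S\min(\mu^{\frac12+\delta},\mu^{-\delta})\quad\text{for all }\mu .
\]
Fix $0<\delta_1<\min(\delta/2,1-2/p)$.

\begin{lem}\label{lem:step}
There is $\eta_0>0$, independent of $\varepsilon_0$, with the following property. If the solution is smooth, $V$ is admissible on $I$ and $\|Pn-V\|_{Y(I)}\le\eta_0$, then $\cS(I)\lesssim\varepsilon_0$. Moreover, for any small solution,
\begin{equation}\label{smooth}
\|z(t)-z(0)\|_{H^{1+\delta_1}\times H^{\delta_1}}\lesssim 1+t .
\end{equation}
\end{lem}
\begin{proof}
Let $\mathcal U(t)$ be the propagator for $V$. By \eqref{adm}, $\mathcal U$ maps step functions whose values are normalized in $\ell^qL^2$ to a bounded set of $V^q_S$. By duality, $\int^t\mathcal U^{-1}F$ has $V^{q'}$ norm $O(\|F\|_*)$. Since $q'<q$, \eqref{atoms} gives
\begin{equation}\label{duh}
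\|w\|_{V^q_S(I)}\lesssim\|w(\inf I)\|+\|(i\partial_t+\Delta-V)w\|_* .
\end{equation}

Let $X=\|u\|_{V^p_SH^1}+\|u\|_{L^pL^\infty}+\|N\|_{V^p_W}$ on $I$, and suppose $X\le1$. By Proposition \ref{prop:tri} (i) and duality,
\[
\|P_\mu(z_2-z_2(\inf I))\|_{V^p}\lesssim X^2\min(\mu^{\frac12+\delta},\mu^{-\delta}).
\]
Put $\Omega=\sum_{\mu\ge1}\Omega_\mu$, $\Omega_\mu=\Delta^{-1}(n_\mu u_{\le\mu/8})$, and $w=u-\Omega$. Since $\partial_tn=D\im N$,
\begin{equation}\label{dOmega}
i\partial_t\Omega_\mu=\Delta^{-1}\bigl(i(D\im N_\mu)u_{\le\mu/8}-n_\mu\Delta u_{\le\mu/8}+n_\mu(nu)_{\le\mu/8}\bigr).
\end{equation}
H\"older's and Bernstein's inequalities give $\|\Omega_\mu\|_{L^\infty L^2}\lesssim\mu^{-3/2}X^2$ and
\[
\mu^2\|\Omega_\mu\|_{L^pL^2}+\|(i\partial_t+\Delta)\Omega_\mu\|_{L^pL^2}\lesssim X^2 .
\]
Cutting time into intervals of length $\mu^{-2}$, we get $\|\Omega_\mu\|_{V^p_S}\lesssim\mu^{2/p-2}X^2$. Thus $\Omega$ is $O(X^2)$ in $V^p_SH^{1+\delta_1}\cap L^pL^\infty$.

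Next, $(i\partial_t+\Delta)w=(Pn)w+F$, where
\[
F=(Pn)\Omega+\Bigl((n-Pn)u-\sum_{\mu\ge1}n_\mu u_{\le\mu/8}\Bigr)-i\partial_t\Omega .
\]
We claim that $\|\langle\nabla\rangle^{1+\delta_1}F\|_*\lesssim X^2$. The middle term and the two quadratic terms in \eqref{dOmega} are covered by Proposition \ref{prop:tri} (i). The remaining terms are placed in the dual Strichartz space $L^{8/5}L^{4/3}$, using
\[
\|n_\mu\|_{L^4L^4}\lesssim\mu^{\frac12}X,\qquad \|nu\|_{L^{8/3}L^2}+\mu^2\|\Omega_\mu\|_{L^{8/3}L^2}\lesssim X\|u\|_{L^{8/3}L^\infty}\lesssim X^2 .
\]
Proposition \ref{prop:tri} (i) also gives $\|(\nabla Pn)w\|_*\lesssim X^2$. Apply \eqref{duh} to $w$ and $\nabla w$, and note that $V^q_SH^1\subset L^pL^\infty$. We obtain $X\lesssim\varepsilon_0+\eta_0X+X^2$, and the same holds on subintervals. By continuity, $X\lesssim\varepsilon_0$.

If $|I|\le1$, we can take $V=0$, and
\[
\|\langle\nabla\rangle^{1+\delta_1}((Pn)w)\|_*\lesssim\sum_{\mu\le1\le\lambda}\lambda^{\delta_1}\min(\mu^{\frac32},\mu^{-\frac12}\lambda^{-\delta})\lesssim1 .
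\]
This proves \eqref{smooth} for smooth solutions, and hence in general by approximation.
\end{proof}

\begin{lem}\label{lem:count}
Let $I=[a,b]$. Suppose that $P\re e^{-itD}z_2(a)=V+V'$, where $V$ is admissible on $I$, and that for some $K\ge1$
\[
\sum_{j\le M}\|V'\|_{Y(I_j)}\le KM^{\frac23}+\tfrac12\eta_0M
\]
for all disjoint $I_1,\dots,I_M\subset I$. Then $\cS(I)\lesssim K^3$.
\end{lem}
\begin{proof}
Removing high frequencies from the data at time $a$ does not affect the hypothesis, so we may assume that the solution is smooth. Cut $I$ into consecutive intervals $I_1,\dots,I_M$ with $\|Pn-V\|_{Y(I_j)}\le\eta_0$, where equality holds for $j<M$. By Lemma \ref{lem:step}, it suffices to show $M\lesssim K^3$.

Let $N'=N-e^{-itD}z_2(a)$ and $\mu\le1$. Collect the $I_j$ into consecutive groups of $m=\lceil\mu^{-\delta}\rceil$ intervals. On each group, $N'_\mu$ is a free wave of norm $O(\varepsilon_0)$ plus a remainder of $V^p_W$ norm $O(\varepsilon_0m\mu^{1/2+\delta})$. On the first group the free wave is zero, and there are at most $M/m$ other groups. By Proposition \ref{prop:tri} (iii) and (i),
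\[
\sum_j\|N'_\mu\|_{Y(I_j)}\lesssim\varepsilon_0M\bigl(\mu^{-\delta'}m^{-\frac13}+m\mu^{2\delta}\bigr)\lesssim\varepsilon_0M\mu^{\delta/4}.
\]
Hence $(M-1)\eta_0\le KM^{2/3}+\frac12\eta_0M+C\varepsilon_0M$, and the claim follows if $\varepsilon_0\ll\eta_0$.
\end{proof}

Let $n^0=\re e^{-itD}N_0$. Apply Lemma \ref{lem:count} on $[0,T]$ with $V=0$. We bound the frequencies $\mu\le1/T$ of $n^0$ in $L^1L^\infty$, and the others by Proposition \ref{prop:tri} (iii). This gives
\begin{equation}\label{apriori}
\cS([0,T])\lesssim T^{3\delta'},\qquad T\ge1 .
\end{equation}
We now select intervals on which the bound is uniform.

\begin{lem}\label{lem:window}
For each $L>1$ there are arbitrarily large $T$ such that $Pn^0$ is admissible on $[T,T^L]$.
\end{lem}
\begin{proof}
Let $T_1=2$, $T_{k+1}=T_k^{10(L+1)}$ and $W_k=[T_k,T_k^L]$. On real free waves consider the seminorm $[m]_k=\var_{Pm}(W_k)^{1/2}$, and put
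\[
e_k=\inf\bigl\{\|n_1\|+T_k^{1/10}[n_2]_k\ \big|\ n^0=n_1+n_2\bigr\}.
\]
By the Hahn--Banach theorem there are real $\psi_k\in\cH$ such that $\langle n^0,\psi_k\rangle=e_k$ and $|\langle m,\psi_k\rangle|\le\min(\|m\|,T_k^{1/10}[m]_k)$ for all $m$.

Since $[m]_j\le T_j^L\|Pm\|_{L^\infty(W_j\times\R^3)}$, the wave $\psi_j$ is an integral of the waves $m_{t',x'}=\cos((t-t')D)P\delta_{x'}$, $t'\in W_j$, against a measure of mass at most $T_j^{L+1}$. Let $k>j$ and $J\subset W_k$. Proposition \ref{prop:disp} and the usual decay of waves give $\|A_{Pm_{t',x'}}(J)\|\lesssim\min(1,|J|)/\inf J$. Therefore
\[
|\langle\psi_j,\psi_k\rangle|\le T_k^{1/10}[\psi_j]_k\lesssim T_k^{1/10}T_j^{L+1}T_k^{-1/2}\le T_k^{-3/10}.
\]
So $(\psi_k)$ satisfies Bessel's inequality, and $\sum e_k^2<\infty$. In particular $\liminf e_k^2\,k\log k=0$. Since $\log\log T_k^L\sim_Lk$, Proposition \ref{prop:lin} applies to $Pn_1+Pn_2$ on $W_k$ for infinitely many $k$.
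\end{proof}

\begin{lem}\label{lem:unif}
Let $L>C_1:=1+4/\delta$, and let $T$ be large and as in Lemma \ref{lem:window}. Then $\cS([T^{C_1},T^L])\lesssim1$, uniformly in $L$ and $T$.
\end{lem}
\begin{proof}
For $I=[a,b]$ with $a\ge0$ and $b\ge1$, let $n_I=\re e^{-itD}(z_2(b)-z_2(a))$ be the wave emitted during $I$. Suppose $\cS(I)\le S$ with $S\ge1$. Then $\|P_\mu n_I\|\lesssim\min(1,S\mu^{1/2+\delta})$, so Proposition \ref{prop:tri} (iii) gives
\begin{equation}\label{recent}
\sum_{j\le M}\|Pn_I\|_{Y(I_j)}\lesssim S^{2\delta'}M^{\frac23}.
\end{equation}
Also, $n_I=-\int_I\bigl(\partial_{t'}\cos((t-t')D)\bigr)|u(t')|^2dt'$. Integrate by parts and use $\partial_t|u|^2=-2\nabla\cdot\im(\bar u\nabla u)$. Then Proposition \ref{prop:disp} gives $\|A_{P_\mu n_I}(J)\|\lesssim1/K$ for $\mu\le1$, $K\ge2$ and $J\subset[Kb,\infty)$. By Proposition \ref{prop:tri} (ii),
\begin{equation}\label{old}
\|Pn_I\|_{Y(J)}\lesssim SK^{-\delta},\qquad J\subset[Kb,\infty).
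\end{equation}

Put $S_i=T^{2^{-i}}$, $t_0=0$, $t_1=T$ and $t_{i+2}=t_{i+1}S_i^{2/\delta}$, so that $t_i\le T^{C_1}$. By \eqref{apriori}, $\cS([t_0,t_1])\le S_0$. Suppose that $\cS([t_l,t_{l+1}])\le S_l$ for all $l\le i$, and that $S_i$ exceeds a large absolute constant. We have
\[
\re e^{-itD}z_2(t_{i+1})=n^0+\sum_{l\le i}n_{[t_l,t_{l+1}]} .
\]
Apply Lemma \ref{lem:count} on $[t_{i+1},T^L]$ with $V=Pn^0$. We use \eqref{recent} for $l=i$. By \eqref{old}, the terms $l<i$ contribute $O(\sum_{l<i}S_l^{-1})\le\eta_0/2$ on each interval. Hence
\[
\cS([t_{i+1},T^L])\le CS_i^{6\delta'}\le S_{i+1}.
\]
The induction continues until $S_i\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Use the inner product $\re(\langle\cdot,\cdot\rangle_{H^1}+\frac12\langle\cdot,\cdot\rangle_{L^2})$ on the energy space, and let $y(t)=z(t)-z(0)$. We claim that, for some $\delta_2>0$,
\begin{equation}\label{orth}
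|\langle y(t),y(s')-y(s)\rangle|\lesssim ts^{-\delta_2},\qquad 2\le2t\le s\le s' .
\end{equation}
By \eqref{smooth}, replacing $y(t)$ by $P_{\le\Lambda}y(t)$ costs $t\Lambda^{-\delta_1}$. Since $nu$ is bounded in $L^1$, the dispersive estimate for $e^{it\Delta}$ bounds the first component by $\Lambda^2ts^{-1/2}$. The second component equals $\frac12\int_s^{s'}\!\int m|u|^2$, where
\[
m(\tau)=\int_0^t\cos((\tau-t')D)D^2P_{\le\Lambda}|u(t')|^2\,dt',\qquad\|m_\mu\|\lesssim\mu .
\]
For $R\ge2t$, Propositions \ref{prop:disp} and \ref{prop:tri} (ii) give $\|m\|_{Y([R,2R])}\lesssim\Lambda^2(t/R)^\delta$. By \eqref{apriori}, the second component is $O(\Lambda^2ts^{-\delta/2})$. Taking for $\Lambda$ a small power of $s$ proves \eqref{orth}.

The bounded curve $y$ lies in the closed span of $\{y(t)\}_{t\ge1}$ for large times, so \eqref{orth} shows that it has a weak limit $y_+$. Let $C_2=2/\delta_2$. By Lemma \ref{lem:unif}, the $p$-variation of $z$ on $[T^{C_1},T^L]$ is $O(1)$. As $L\to\infty$, this interval contains arbitrarily many disjoint intervals $[t,t^{C_2}]$. Hence there are $t_k\to\infty$ with $y(t_k^{C_2})-y(t_k)\to0$. By \eqref{orth},
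\[
\|y(t_k)\|^2=\langle y(t_k),y(t_k^{C_2})\rangle+o(1)=\langle y(t_k),y_+\rangle+o(1)\to\|y_+\|^2 .
\]
Thus $z(t)$ converges weakly to some $(u_+,N_+)$, and strongly along $t_k$.

Conservation of mass now gives $z_1(t)\to u_+$ in $L^2$. Hence $\|u(t)\|_{L^4}\to0$ and $\int n|u|^2\to0$. By conservation of mass and energy, $\|z(t)\|$ has a limit, which must be $\|(u_+,N_+)\|$. So $z(t)$ converges strongly.
\end{proof}

\section{Key estimates for free waves}
In this section $u=e^{it\Delta}f$ and $v=e^{it\Delta}g$, and by density $f,g$ may be taken in the Schwartz class. We write free waves as
\[
n(t,x)=\int_{\Sp^2}\int_{\R}h(\rho,\omega)e^{i\rho(x\cdot\omega-t)}\rho^2\,d\rho d\omega,\qquad\|n\|=c\|h\|_{L^2(\rho^2d\rho d\omega)},
\]
with $\rho$ of either sign. The resonance function is
\[
\Phi(\xi,\rho,\omega)=|\xi+\rho\omega|^2-|\xi|^2-\rho=\rho(2\xi\cdot\omega+\rho-1).
\]
We have $\langle A_n(\phi)f,g\rangle=\langle n,B_\phi(f,g)\rangle_{\cH}$, where
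\begin{equation}\label{defB}
B_\phi(f,g)(t)=\int\phi(t')\cos((t-t')D)(\bar uv)(t')\,dt' .
\end{equation}

\begin{lem}\label{lem:two}
Let $\phi$ be a bump on an interval $L$ of length $b$, and put
\[
\beta(\rho,\omega)=\iint\phi(\rho t)e^{it\Phi}\widehat f(\xi)\overline{\widehat g(\xi+\rho\omega)}\,d\xi dt,\qquad m_b=b\langle b(\zeta\cdot\omega-1)\rangle^{-2}.
\]
Let $\Psi(\zeta,k)=\widehat f(\frac\zeta2-k)\widehat g(\frac\zeta2+k)$, and let $\check\Psi(\zeta,y)$ be its inverse Fourier transform in $k$. Then
\begin{equation}\label{two1}
\iint|\beta|^2\rho^2d\rho d\omega\lesssim\iint|\check\Psi(\zeta,y)|^2\int_{\pm y\cdot\omega\in L+L}m_b\,d\omega\,dyd\zeta .
\end{equation}
If $\widehat f$ or $\widehat g$ is supported in a ball of radius $\sigma$, then
\begin{equation}\label{two2}
\iint_{|\rho|\sim\mu}|\beta|^2\rho^2d\rho d\omega\lesssim\iint|\Psi(\zeta,k)|^2\int_{\Omega(k)}m_b\,d\omega\,dkd\zeta ,
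\end{equation}
where $\Omega(k)$ is a union of two caps of radius $O(\sigma/\mu)$.
\end{lem}
\begin{proof}
The integral in $t$ equals $|\rho|^{-1}\widetilde\phi(\Phi/\rho)$, where $\widetilde\phi(\tau)=\int\phi(t)e^{it\tau}dt$. Fix $\omega$, expand $|\beta|^2$ with a second variable $\xi'$, and put
\[
\zeta=\xi+\xi'+\rho\omega,\quad 2k=\xi'-\xi+\rho\omega,\quad s=(\xi-\xi')\cdot\omega,\quad e=\zeta\cdot\omega-1 .
\]
If $\mathcal R$ denotes the rotation by $\pi$ about $\omega$, then
\[
\int|\beta|^2\rho^2d\rho=c\iiint\widetilde\phi(e+s)\overline{\widetilde\phi(e-s)}\,\Psi(\zeta,k)\overline{\Psi(\zeta,\mathcal Rk+s\omega)}\,dsdkd\zeta .
\]
The Fourier transform in $s$ of the kernel is $2\pi\int\phi(t)\overline{\phi(\tau-t)}e^{ie(2t-\tau)}dt$. It is $O(m_b)$ and vanishes unless $\tau\in L+L$. Since $\mathcal R$ preserves $y\cdot\omega$, Plancherel's theorem and the Cauchy--Schwarz inequality give \eqref{two1}. For \eqref{two2}, keep the restriction $|\rho|\sim\mu$ and take absolute values. The kernel has $L^1_s$ norm $O(m_b)$, and both $2k$ and $2(\mathcal Rk+s\omega)$ equal $\rho\omega+O(\sigma)$.
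\end{proof}

We record an elementary fact. On the circle $\{\omega\cdot\zeta=\gamma|\zeta|\}$, with azimuth $\varphi$,
\begin{equation}\label{circle}
|\{\varphi\mid|y\cdot\omega|\le b\}|\lesssim\bigl(b/\Upsilon(\gamma)\bigr)^{\frac12},\qquad\Upsilon(\gamma)^2=|y_\parallel|^2\gamma^2+|y_\perp|^2(1-\gamma^2),
\end{equation}
where $y_\parallel,y_\perp$ are the components of $y$ relative to $\zeta$. Since $\Upsilon^2$ is a quadratic polynomial, the mean of $\Upsilon^{-1/2}$ over any interval is $O((\sup\Upsilon)^{-1/2})$.

Next is the estimate on the light cone.

\begin{lem}\label{lem:cone}
Let $a>0$, and let $J_k\subset(0,\infty)$ be disjoint intervals. For each $f$ there is $(\alpha_k)$ with $\|\alpha\|_{\ell^6}\lesssim\|f\|$ such that
\[
\Bigl|\int_{J_k}at\,\bigl[\cos(atD)(u\bar v)(t)\bigr](0)\,dt\Bigr|\le\alpha_k\|g\|\qquad\text{for all }g .
\]
The same holds for functions with values in a Hilbert space.
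\end{lem}
\begin{proof}
By scaling we take $a=1$. By Kirchhoff's formula, the integrand is the mean of $(r+r^2\partial_r)(u\bar v)$ over the sphere $r=t$. Write $u=(it)^{-3/2}e^{i|x|^2/4t}\,\overline U(1/t,x/t)$, and similarly define $V$ from $v$. Then $U,V$ are free solutions with norms $\|f\|,\|g\|$, and the integral becomes
\[
\frac1{4\pi}\int_{1/J_k}\int_{\Sp^2}\bigl(\overline{(\tfrac12+\partial_r)U}\;V+\overline U\,(\tfrac12+\partial_r)V\bigr)\,d\omega ds .
\]
Each spherical harmonic component of $U$ is $r^{-1/2}\int_0^\infty J_\nu(r\sqrt E)e^{-isE}F(E)\,dE$, where $\nu\ge\frac12$ and $\|F\|_{L^2}$ is comparable to the norm of the component. At $r=1$, the Fourier transforms in $s$ of $U$ and $(\frac12+\partial_r)U$ are thus $J_\nu(\sqrt E)F$ and $\sqrt EJ'_\nu(\sqrt E)F$. The uniform asymptotics of Bessel functions \cite[Chapter 11]{Ol} give the standard bounds
\[
|J_\nu(\sqrt E)|^2\lesssim w^{-1},\qquad|\sqrt EJ_\nu'(\sqrt E)|^2\lesssim w,\qquad w=(|E-\nu^2|+\nu^{\frac43})^{\frac12}.
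\]
On the Fourier side, multiplication by $\mathbf 1_{1/J_k}$ is a projection $\Pi_k$. The map $(\Pi_k)_k$ is bounded from $L^2$ to $\ell^2L^2$. It is also bounded from $L^2(w^{\pm3/2})$ to $\ell^\infty L^2(w^{\pm3/2})$, because these weights are uniformly in $A_2$. By interpolation it maps $L^2(w^{\pm1})$ to $\ell^6L^2(w^{\pm1})$. We conclude by Plancherel's theorem and summation over the components.
\end{proof}

The weight $t$ can be removed by writing $1/t$ as a superposition of characteristic functions. By translation and time reversal, for every $(t',x')$ and disjoint intervals $J_k$,
\begin{equation}\label{dispW}
\Bigl|\int_{J_k}\bigl[\cos((t-t')D)(u\bar v)(t)\bigr](x')\,dt\Bigr|\le\frac{\alpha_k\|g\|}{\dist(t',J_k)},\qquad\|\alpha\|_{\ell^6}\lesssim\|f\| .
\end{equation}
Here $\alpha$ does not depend on $g$. By averaging, we may insert $P_\mu$ and bumps on the $J_k$. The case of one interval proves Proposition \ref{prop:disp}.

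\begin{prop}\label{prop:bdd}
For all $n\in\cH$ and all intervals $I$ we have $\|A_n(I)\|\lesssim\|n\|$. If $|\zeta|\gtrsim\lambda\ge1$ on $\supp\widehat f+\supp\widehat g$, then $\|B_I(f,g)\|\lesssim\lambda^{-1/3}\|f\|\|g\|$.
\end{prop}
\begin{proof}
It suffices to take $I=(0,\infty)$ and $\|f\|=\|g\|=1$. Write $\mathbf 1_I=\int_0^\infty\phi(\cdot/b)\frac{db}b$ with a nonnegative bump $\phi$ on $[1,2]$, and let $B^b=B_{\phi(\cdot/b)}(f,g)$. Substituting $b\mapsto b/|\rho|$ and using \eqref{two1}, we get
\[
\int\|B^b\|^2\frac{db}b\lesssim\sup_{\zeta,y}\sum_{s\in2^{\mathbb N}}s^{-2}\int b\,\bigl|\{\omega\in Z_{b,s}\mid|y\cdot\omega|\sim b\}\bigr|\frac{db}b,
\]
where $Z_{b,s}=\{|\zeta\cdot\omega-1|\le s/b\}$ has area $O(s/(b\langle\zeta\rangle))$. Let $\Upsilon_b=\sup_{Z_{b,s}}|y\cdot\omega|$, which is nonincreasing in $b$. By \eqref{circle}, the integral on the right is at most
\[
Cs\langle\zeta\rangle^{-1}\int_{b\lesssim\Upsilon_b}(b/\Upsilon_b)^{\frac12}\frac{db}b\lesssim s\langle\zeta\rangle^{-1}.
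\]
So for $d\ge2$, the part $|\log(b/b')|\le d$ of $\|B_I\|^2=\iint\langle B^b,B^{b'}\rangle\frac{db}b\frac{db'}{b'}$ is $O(d\sup\langle\zeta\rangle^{-1})$.

The part $b'<e^{-d}b$ has the form
\[
\int_0^{2e^{-d}}\chi(\theta)\int_0^\infty t\,\bigl\langle\cos((1-\theta)tD)(\bar uv)(t),(\bar uv)(\theta t)\bigr\rangle\,dt\,d\theta,\qquad0\le\chi\le1 .
\]
For fixed $\theta$, the functions $u(t,x_1)v(\theta t,x_2)$ and $v(t,x_1)u(\theta t,x_2)$ solve the Schr\"odinger equation with the operator
\[
\Delta_{x_1}+\theta\Delta_{x_2}=(1+\theta)\Delta_y+\tfrac\theta{1+\theta}\Delta_X,\qquad y=x_1-x_2,\quad X=\tfrac{\theta x_1+x_2}{1+\theta}.
\]
The integral in $t$ involves only their inner product in $L^2_X$, so it is $O(1)$ by Lemma \ref{lem:cone} in the variable $y$. Hence $\|B_I\|^2\lesssim d\sup\langle\zeta\rangle^{-1}+e^{-d}$, and both claims follow.
\end{proof}

There is a companion of \eqref{dispW} for the Schr\"odinger output, with a loss at low frequency.

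\begin{lem}\label{lem:dispS}
For every $(t',x')$, $f$ and disjoint intervals $J_k$, there is $\alpha$ with $\|\alpha\|_{\ell^6}\lesssim\|f\|$ such that
\[
\bigl|[e^{it'\Delta}A_{n_\mu}(J_k)f](x')\bigr|\le\frac{\alpha_k\|n_\mu\|}{\mu\dist(t',J_k)}\qquad\text{for all }n\in\cH .
\]
\end{lem}
\begin{proof}
We take $(t',x')=0$. The left side is a constant times the pairing of $h$ with $\int_{J_k}e^{it(\rho^2-\rho)}f(2t\rho\omega)\,dt$. After inserting the weight $t$, which is removed as before, this function becomes
\[
\pm\frac1{4\rho^2}\int_{2\rho J_k}e^{ir(\rho-1)/2}\,rf(r\omega)\,dr .
\]
By \cite{OSTTW}, the $6$-variation in $a$ of $\int_{-\infty}^ae^{ir\tau}F(r)\,dr$ has $L^2_\tau$ norm $O(\|F\|_{L^2(\R)})$. Apply this to $F=rf(r\omega)$ and integrate in $\omega$.
\end{proof}

Finally we need two estimates which use no cancellation. Suppose that $h$ is supported where $|\rho|\sim\mu\lesssim c_0$ and $\omega\in\Omega$, and put
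\[
a_\sigma f(\xi')=\iint|h(\rho,\omega)||\widehat f(\xi'-\rho\omega)|\,\delta\bigl(\Phi(\xi'-\rho\omega,\rho,\omega)-\sigma\bigr)\rho^2d\rho d\omega .
\]
This function dominates the space-time Fourier transform of $H_n(t)f$.

\begin{lem}\label{lem:pos}
Let $\|n\|=\|f\|=1$. Then $\int\|a_\sigma f\|^2d\sigma\lesssim\mu^2$. If $R\mu^2\gg1$, then
\begin{equation}\label{pos}
R\int_{|\sigma|\le1/R}\|a_\sigma f\|^2d\sigma\lesssim\mu R\,\sup_\zeta\bigl|\{\omega\in\Omega\mid|\zeta\cdot\omega-1|\lesssim(\mu R)^{-1}\}\bigr|\lesssim1,
\end{equation}
where $\zeta\in\supp\widehat f+\bigcup_\sigma\supp a_\sigma f$. Consequently, for a bump $\phi$ on an interval of any length $R$,
\begin{equation}\label{square}
\sum_{j\in\Z}\|A_n(\phi(\cdot-jR))f\|^2\lesssim\min(1,R\mu^2).
\end{equation}
\end{lem}
\begin{proof}
Let $\Phi'=\Phi(\xi'-\rho\omega,\rho,\omega)=\rho(2\xi'\cdot\omega-\rho-1)$. The first claim reduces, by the Cauchy--Schwarz inequality, to $\iint_{|\rho|\sim\mu}\delta(\Phi'-\sigma)\rho^2d\rho d\omega\lesssim\mu^2$. For this, integrate first in $\omega$ if $|\xi'|\ge1/8$, and first in $\rho$ otherwise.

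For \eqref{pos}, test against $G(\xi',\sigma)\ge0$ supported in $|\sigma|\le1/R$. We have
\[
\Bigl(\int|\widehat f(\xi)|G(\xi+\rho\omega,\Phi)\,d\xi\Bigr)^2\le\iint_{|\Phi|\le1/R}|\widehat f(\xi)|^2G(\xi',\Phi')^2d\xi d\xi' .
\]
Here $\Phi+\Phi'=2\rho((\xi+\xi')\cdot\omega-1)$ and $|\partial_\rho\Phi'|=|\Phi'/\rho-\rho|\sim\mu$. Integrate against $\rho^2d\rho d\omega$, changing the variable $\rho$ to $\Phi'$. Lastly, \eqref{square} follows by Plancherel's theorem in time.
\end{proof}

\section{Proof of the trilinear estimate}
\begin{lem}\label{lem:gram}
Let $I_1,\dots,I_M$ be disjoint intervals, and let $X_j$ be vectors in a Hilbert space with $\|X_j\|\le\nu$. Suppose that, for all $j$ and all sets $\mathcal J$ of indices,
\[
\sum_{k\in\mathcal J}|\langle X_j,X_k\rangle|\le\Gamma\,\bigl\||I_j|/\dist(I_j,I_k)\bigr\|_{\ell^r(k\in\mathcal J)} .
\]
Then, for $d\ge1$,
\[
\Bigl\|\sum X_j\Bigr\|^2\lesssim d\nu\sum\|X_j\|+\begin{cases}\Gamma M\log2M&(r=1),\\ \Gamma Md^{-1/6}&(r=6/5).\end{cases}
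\]
\end{lem}
\begin{proof}
It suffices to sum over pairs with $|I_k|\ge|I_j|$. On either side of $I_j$, the $m$-th such interval is at distance at least $(m-1)|I_j|$. Use the trivial bound for $m\le d+1$ and the hypothesis for the rest.
\end{proof}

Let all data have norm at most $1$. By \eqref{defB} and \eqref{dispW}, the lemma applies to $X_j=B_{I_j}(f_j,g_j)$ with $\Gamma\lesssim1$. By Lemma \ref{lem:dispS}, it applies to $X_j=A_{P_\mu n_j}(I_j)f_j$ with $\Gamma\lesssim1/\mu$. In both cases we use that the source on $I_j$ is bounded in $L^1_x$. We can take $r=1$ in general, and $r=6/5$ if the $f_j$ are all equal. By duality and Proposition \ref{prop:bdd}, the first case gives
\begin{equation}\label{var}
\sum_{j\le M}\|A_n(I_j)\|\lesssim(M\log2M)^{\frac12}\|n\|,\qquad\sum_{j\le M}\|A_n(I_j)f\|\lesssim M^{\frac12}\|n\|\|f\| .
\end{equation}
Put $[f]_I=\sup_{\|n\|\le1}\|A_{n_\mu}(I)f\|$. Then we also get
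\begin{equation}\label{far}
\begin{split}
\Bigl(\sum_j\|A_{n_\mu}(I_j)f\|\Bigr)^2&\lesssim d\sum_j[f]_{I_j}+Md^{-\frac16},\\
\Bigl(\sum_j\|P_\mu B_{I_j}(f,g)\|\Bigr)^2&\lesssim d\sum_j[f]_{I_j}+\mu^{-1}Md^{-\frac16},
\end{split}
\end{equation}
and the same bounds hold for bumps on the $I_j$.

Let $m=\min(1,\mu)$. Since $A_n(I)^*=A_{\bar n}(I)$, the second case with $r=1$ gives
\begin{equation}\label{varS}
\sum_j[f]_{I_j}\lesssim m^{-\frac12}M^{\frac23}.
\end{equation}
Taking $d=M^{2/7}$ in \eqref{far}, we pass below the exponent $1/2$:
\begin{equation}\label{gain}
\sum_j\|A_{n_\mu}(I_j)f\|+\sum_j\|P_\mu B_{I_j}(f,g)\|\lesssim m^{-\frac12}M^{\frac{10}{21}} .
\end{equation}

Let $\mu\ge1$. By \eqref{gain}, any interval $I$ can be cut into $O(M)$ pieces with $\|A_{n_\mu}(I_j)f\|\le M^{-11/21}$. Lemma \ref{lem:gram} then gives $\|A_{n_\mu}(I)f\|^2\lesssim M^{-1/21}+M/\mu$, and we take $M\sim\mu^{1/2}$. If instead $\lambda\gg\max(1,\mu)$, we split $\widehat f$ into finitely many narrow cones and use Proposition \ref{prop:bdd}. In the setting of Proposition \ref{prop:tri} (i), we thus have
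\begin{equation}\label{high}
|\langle A_{n_\mu}(I)f,g\rangle|\lesssim\max(1,\mu,\lambda)^{-\frac1{84}} .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:tri}]
Let $\mathcal T$ be the trilinear integral when the three profiles are step functions with $M_1\le M_2\le M_3$ steps, in some order. There are $O(M_2)$ intervals on each of which only one profile varies, and $O(M_1)$ intervals on each of which at most two vary. So \eqref{gain}, \eqref{var}, \eqref{varS} and concavity give
\[
|\mathcal T|\lesssim m^{-\frac12}\min\bigl(M_2(M_3/M_2)^{\frac{10}{21}},\,M_1(M_3/M_1)^{\frac23}\bigr).
\]
The geometric mean with weights $15/16$ and $1/16$ yields
\begin{equation}\label{49}
|\mathcal T|\lesssim m^{-\frac12}(M_1M_2M_3)^{0.49}.
\end{equation}
Also, $|\mathcal T|$ is at most $CM_3$ times the bound for free solutions on one interval. We take the geometric mean of this with \eqref{49}, giving weight $1/200$ to \eqref{high}, or weight $\delta=1/16800$ to $\sup_J\|A_{n_\mu}(J)\|$. The exponent of $M_1M_2M_3$ is then at most $0.495<1/p$, so \eqref{atoms} proves (i) and (ii).

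For (iii), suppose that on each $I_j$ the two Schr\"odinger profiles have $M_2$ and $M_3$ steps. Put $\theta=2\delta'$. By \eqref{var} and \eqref{49}, the sum over $j$ is at most
\[
C\min\bigl((MM_2M_3)^{\frac12+\theta^2},\,\mu^{-\frac12}M(M_2M_3)^{0.49}\bigr)\lesssim\mu^{-\delta'}M^{\frac23}(M_2M_3)^{\frac12-\frac\theta{200}} .
\]
It remains to fix $p>2$ with $1/p>1/2-\theta/200$ and apply \eqref{atoms}.
\end{proof}

\section{The second iterate at low frequency}
In this section $|I|\le T$, and all waves have norm at most $1$ and frequencies in $\{|\eta|\le c_0\}$. In particular they are bounded. Ordering the terms by size, we deduce from \eqref{var} that, for $M$ disjoint intervals,
\begin{equation}\label{l2}
\sum_j\|A_n(J_j)\|^2\lesssim(\log2M)^2\|n\|^2,\qquad\sum_j\|A_n(J_j)f\|^2\lesssim(\log2M)\|n\|^2\|f\|^2 .
\end{equation}
Since also $\sum\|A_n(J_j)\|\lesssim T$, the same argument gives $\var_n(I)\lesssim\cL^2$. The function $\var_n$ is continuous and superadditive. So $I$ can be cut into $O(\cL^{C+2})$ intervals with $\var_n\le\cL^{-C}$.

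For a family of operators we put $[G]=\sup_{\|f\|=\|g\|=1}\sum_j|\langle G_jf,g\rangle|$. Define
\[
A^{(2)}_{n,n'}(J)=\iint_{s<t,\ s,t\in J}H_{n'}(t)^*H_n(s)\,dsdt,\qquad A^{(2)}_n=A^{(2)}_{n,n}.
\]

\begin{prop}\label{prop:second}
Let $\|n\|\le\varepsilon$, where $1/\ell\le\varepsilon\le1$. Any partition of $I$ into $\cL^{O(1)}$ intervals has a refinement $\{I_j\}$ with $\cL^{O(1)}$ intervals such that $A_n^{(2)}(I_j)=G_j'+G_j''$ and
\begin{equation}\label{GG}
[G']\lesssim\varepsilon^2,\qquad[G'']\lesssim\ell\varepsilon^2,\qquad\sum_j\|G_j''\|\lesssim\ell^3 .
\end{equation}
\end{prop}

The essential point is that the first bound has no loss.

\subsection{Interactions away from the sound speed}
\begin{lem}\label{lem:away}
There is $\delta_3>0$ with the following property. Assume either that $|2\xi|\ge1+c_1$ on $\supp\widehat f$, or that $|\Phi|\gtrsim|\rho|$ on $\supp\widehat f\times\supp h$. Then, for disjoint $J_j\subset I$,
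\[
\sum_{j\le M}\|A_n(J_j)f\|\lesssim\cL^2M^{\frac12-\delta_3}\|f\| .
\]
\end{lem}
\begin{proof}
Let $\|f\|=1$. In the second case, $H_{n_\mu}(t)f$ has time frequencies $\gtrsim\mu$, and its $L^2_{t,x}$ norm is $O(\mu)$ by Lemma \ref{lem:pos}. It thus has a primitive of $L^2_{t,x}$ norm $O(1)$, and so $\sum\|A_{n_\mu}(J_j)f\|^2\lesssim\mu$. Take the geometric mean of the resulting bound $(\mu M)^{1/2}$ and \eqref{gain} with weights $2/3$ and $1/3$, and sum in $\mu$.

In the first case, the trivial bound lets us assume $M\le T^3$ and $\mu\ge T^{-2}$. Up to an error supported on a set of measure $O(T^{-4})$, each $\mathbf 1_{J_j}$ is a sum of bumps on subintervals, with $O(1)$ bumps of each dyadic length $R$. Fixing $\mu$ and $R$ costs $\cL^2$. By \eqref{far}, it then suffices to bound $\sum[f]_{\phi_j}$ by a power of $M$ less than $1$. By duality this follows from the next claim.

\emph{Let $\phi,\phi'$ be bumps on intervals of length $R$ centered at $0$ and $\tau=KR$, where $K\ge1$. Let $w=A_{n_\mu}(\phi)g$ and $w'=A_{n'_\mu}(\phi')g'$, with data of norm at most $1$ and $\widehat g,\widehat{g'}$ supported in $|2\xi|\ge1+c_1/2$. Then $|\langle w,w'\rangle|\lesssim K^{-1/300}$.}

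By \eqref{square} we may assume $R\mu^2\ge K^{-1/3}$. By almost orthogonality we may assume that $\widehat g,\widehat{g'}$ are supported in balls of radius $c_0$. Put $b=\mu R$ and $b'=b+1/\mu$. For $\pm\rho\sim\mu$, the function $\phi(t)$ is a rapidly convergent sum of bumps in $\rho t$, supported in $|\rho t|\lesssim b$, times bounded functions of $\rho$. So Lemma \ref{lem:two} applies to $\langle w,F\rangle$ for any $F$. After a smooth frequency localization of $F$ at scale $c_0$, we have $|\zeta|\ge1+c_1/4$. Then at each $\omega$ either $m_b\lesssim1$, or the circle in \eqref{circle} has radius $\gtrsim1$ and $\gamma\gtrsim1/|\zeta|$. Therefore \eqref{two1} and \eqref{two2} give
\[
|\langle w,F\rangle|^2\lesssim\int|F|^2W,\quad W=|g|^2*\langle\cdot/b'\rangle^{-\frac12},\qquad\|P_Ew\|^2\lesssim\sigma/\mu,
\]
where $P_E$ is the frequency projection to any ball $E$ of radius $\sigma$.

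Take a smooth partition of unity $\{\chi_i\}$ at scale $\varrho=b'+\tau^{1/2}$, with centers $x_i$. The weight $W$ is slowly varying at scale $b'$, and $\int W^7\lesssim b'^3$. Hence, up to an error $O(\theta^{1/2})$, $w$ is a sum of $O(\theta^{-7})$ terms $\chi_iw$. The same is true of $e^{i\tau\Delta}w'$.

Let $E$ be centered at $(x_k-x_i)/2\tau$. From $e^{i\tau\Delta}(x-2i\tau\nabla)=xe^{i\tau\Delta}$ we get
\[
\|\chi_ke^{i\tau\Delta}\chi_i(1-P_E)\|\lesssim\frac{\varrho+\tau/\varrho}{\tau\sigma}\lesssim\frac\mu\sigma K^{-\frac13}.
\]
With $\sigma=\mu K^{-2/9}$ we obtain $|\langle w,w'\rangle|\lesssim\theta^{1/2}+\theta^{-14}K^{-1/9}$. Take $\theta=K^{-1/150}$.
\end{proof}

\subsection{A singular integral}
\begin{lem}\label{lem:sing}
Let $\alpha,\beta$ be real functions with sufficiently small $C^2(\R)$ norms, and put
\[
\Sigma=x-y+\sqrt{\alpha_+(x)\beta_+(y)}\,\cos(\varphi-\varphi').
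\]

\textup{(i)} For fixed $(y,\varphi')$, the image of the measure $dxd\varphi$ under $\Sigma$ has density $O(1)$. If $K\gg1$ and $x$ is restricted to a set on which $0<\alpha(x)\le K^{-2}a^2\beta_+(y)$ and $|\alpha'(x)|\ge a$, then the density is $O(1/K)$. The same holds with the two sets of variables exchanged.

\textup{(ii)} The kernel $\Sigma^{-1}\mathbf 1_{|\Sigma|>\epsilon}$ defines an operator on $L^2(\R\times\Sp^1)$ of norm $O(1)$, uniformly in $\epsilon>0$.
\end{lem}
\begin{proof}
(i) The set $\{\alpha\le0\}$ contributes at most $2\pi$. The rest has density $2\int_{Q<0}|Q|^{-1/2}dx$ at $s$, where $Q(x)=(x-y-s)^2-\alpha(x)\beta_+(y)$. This is $O(1)$ because $Q''\ge1$. On the restricted set, $Q<0$ implies $|Q|\le(a\beta_+/K)^2$ and $|Q'|\gtrsim a\beta_+$, which gives $O(1/K)$.

(ii) Let $\mathcal M$ be the sum of the maximal Hilbert transform and the Hardy--Littlewood maximal operator. The function $\Theta=\alpha_++\beta_++\epsilon$ has a small Lipschitz constant. So we can partition $\R$ into intervals $L$ with $\Theta\le|L|\le2\Theta$ on $100L$. For $x\in L$ and $y\notin9L$, the kernel is $(x-y)^{-1}+O(|L|^{1/2}|x-y|^{-3/2})$, and this part is dominated by $\mathcal M$.

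The intervals $9L$ have bounded overlap, so it remains to bound the operator on each $L^2(9L\times\Sp^1)$. This is trivial if $\epsilon\ge|L|/4$. Otherwise we may assume by symmetry that $\beta\sim|L|$ on $100L$. There $|\partial_y\Sigma+1|\le\frac12$ and $|\partial_y^2\Sigma|\lesssim1/|L|$, and $\Sigma$ has a zero $y_0=y_0(x,\varphi,\varphi')$. Hence
\[
\Bigl|\int\Sigma^{-1}\mathbf 1_{|\Sigma|>\epsilon}F(y)\,dy\Bigr|\lesssim\mathcal MF(y_0)\qquad\text{if }\supp F\subset9L .
\]
By (i), the image of $dxd\varphi$ under $y_0$ has bounded density. The claim follows from the $L^2$ boundedness of $\mathcal M$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:second}}
Let $\|f\|=\|g\|=1$.

\smallskip
\noindent\textit{Step 1: reduction to the sound speed.}
Bisecting each $I_j$ repeatedly, $O(\cL)$ times, we obtain
\begin{equation}\label{bisect}
\sum_j|\langle A^{(2)}_{n,n'}(I_j)f,g\rangle|\lesssim\cL\sup\Bigl(\sum_J\|A_n(J)f\|^2\Bigr)^{\frac12}\sup\Bigl(\sum_J\|A_{n'}(J)g\|^2\Bigr)^{\frac12}+\frac1T,
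\end{equation}
where the suprema are over disjoint families of subintervals of the $I_j$. If Lemma \ref{lem:away} applies to $(n,f)$, and $\var_n(I_j)\le\nu^2$ for all $j$, then $\sum_J\|A_n(J)f\|^2\lesssim\cL^4\nu^{\delta_3}$. So, after a refinement which depends only on $n$, the left side of \eqref{bisect} is $O(\cL^{-1})$. The same holds if the lemma applies to $(n',g)$. Such terms are included in $G'$.

This disposes of the frequencies $|2\xi|\ge1+c_1$ of $f$. By a finite decomposition, we may then assume that $\widehat f$ and $\widehat g$ are supported within $3c_0$ of a point $\xi_0$ with $|2\xi_0|\le1+c_1$. In the same way we discard the part of $h$ where $|2\xi_0\cdot\omega-1|>c_1$. We keep the notation $n$ for what remains.

\smallskip
\noindent\textit{Step 2: smooth cutoffs.}
In each $I_j$, take $O(\cL)$ points which approach the endpoints geometrically, with ratio close to $1$, up to distance $T^{-3}$. Between any two consecutive points choose a random cut, whose density is a normalized bump. The two end pieces give a negligible contribution to the integral in $s$. Let $\widetilde J_k$ denote the other random intervals, for all $j$ together, and let $M_1=\cL^{O(1)}$ be their number. Then $\phi_k=\mathbb E\mathbf 1_{\widetilde J_k}$ is a bump on an interval $J_k$, and the concentric intervals $2J_k$ have bounded overlap.

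Put $K=(M_1\cL^4)^2$ and choose dyadic numbers $r_k\sim|J_k|/K^3$. Subdivide $\widetilde J_k$ by a uniformly shifted grid of mesh $mr_k$, where $m$ has a smooth density in $[1,2]$. Two times $s<t$ lie in the same cell with probability $\chi((t-s)/r_k)$, where $\chi\in C_0^\infty([0,\infty))$ and $\chi(0)=1$.

Let $G_j''$ be the expected contribution of the pairs $s<t$ in $I_j$ for which $s\in\widetilde J_k$ and $t$ is not in the cell of $s$. Before taking the expectation, it is a triangular sum $\sum_{a<b}A_n(J^b)^*A_n(J^a)$ over $\cL^{O(1)}$ intervals, minus one product for the last cell of each $\widetilde J_k$. These products satisfy the bounds for $G''$ by \eqref{l2}. For the triangular sums, apply Lemma \ref{lem:stop} to $\sum_{a<b}A_n(J^a)f$, with the $I_j$ as blocks. By \eqref{var}, each of the $O(\ell)$ resulting terms contributes $O(\varepsilon^2)$, so $[G'']\lesssim\ell\varepsilon^2$. Bisection of the index sets and \eqref{l2} give $\sum\|G_j''\|\lesssim\ell^3$.

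It remains to prove
\begin{equation}\label{goal}
\sum_k\Bigl|\iint_{s<t}\phi_k(s)\chi\Bigl(\frac{t-s}{r_k}\Bigr)\langle H_n(s)f,H_n(t)g\rangle\,dsdt\Bigr|\lesssim\varepsilon^2 .
\end{equation}
We decompose the two copies of $n$ into pieces $n^1,n^2$, with amplitudes $h_i$ supported in $|\rho_i|\sim\mu_i$ and with fixed signs of $\rho_i$. Let $\mu_{\max},\mu_{\min}$ be the larger and the smaller of $\mu_1,\mu_2$. The function $k(\sigma)=\int_0^\infty\chi(r/r_k)e^{-ir\sigma}dr$ has a dyadic decomposition
\[
k=\sum_{R\le r_k}k_R,\qquad\supp k_R\subset\{|\sigma|\lesssim1/R\},\qquad|k_R^{(l)}|\lesssim R^{1+l}.
\]
Let $R_0$ be a dyadic number comparable to $C_3/(\mu_1\mu_2)$, where $C_3$ is a large constant.

\smallskip
\noindent\textit{Step 3: the terms $R<R_0$.}
For fixed $R$ and any unimodular constants $c_k$, the kernel $\sum_kc_k\phi_k(s)\check k_R(t-s)$ is smooth at scale $R$ and decays rapidly in $|t-s|/R$. Expand it in Fourier series on squares of side $R$ and use \eqref{square}. These terms contribute at most
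\[
C\sum_{R<R_0}\prod_{i=1,2}\min(1,R\mu_i^2)^{\frac12}\|n^i\|\lesssim\Bigl(\frac{\mu_{\min}}{\mu_{\max}}\Bigr)^{\frac12}\|n^1\|\|n^2\| ,
\]
and the sum over $\mu_1,\mu_2$ is $O(\varepsilon^2)$.

\smallskip
\noindent\textit{Step 4: exchanging the Schr\"odinger waves.}
Only $O(\cL^2)$ pairs $(\mu_1,\mu_2)$ have terms with $R_0\le R\le r_k$. By the choice of $K$, we may ignore errors $O(\cL K^{-1/2})$ for each $k,\mu_1,\mu_2$.

Let $\eta_i=\rho_i\omega_i$. The frequencies of $f$ and $g$ can be written as $\mathsf p+\eta_2$ and $\mathsf p+\eta_1$. The two resonance functions are then
\[
\Phi_i=\kappa_i+2\eta_1\cdot\eta_2,\qquad\kappa_i=\rho_i(2\mathsf p\cdot\omega_i+\rho_i-1).
\]
We group the four factors as
\[
F_1=|\rho_1|^{\frac12}h_1\,\overline{\widehat g(\mathsf p+\eta_1)},\qquad F_2=|\rho_2|^{\frac12}h_2\,\overline{\widehat f(\mathsf p+\eta_2)} .
\]
For fixed $\mathsf p$ we use the coordinates $(\kappa_i,\rho_i,\varphi_i)$, where $\varphi_i$ is the azimuth of $\omega_i$ about $\mathsf p$. By Step 1, $|2\mathsf p|=1+O(c_1)$ and $|\kappa_i|\lesssim c_1\mu_i$. The $L^2(d\mathsf pd\kappa d\rho d\varphi)$ norm of $F_i$ is $O(\|n^i\|)$. Put
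\[
\gamma_i=\frac{1+\kappa_i/\rho_i-\rho_i}{|2\mathsf p|},\qquad\theta_i=(1-\gamma_i^2)_+^{\frac12},\qquad\sigma=\kappa_2+2\rho_1\rho_2\bigl(\gamma_1\gamma_2+\theta_1\theta_2\cos(\varphi_1-\varphi_2)\bigr).
\]
On the supports of $F_1,F_2$, the numbers $\gamma_i,\theta_i$ are the cosine and sine of $\angle(\mathsf p,\omega_i)$, and $\sigma=\Phi_2$. We use these formulas also where $\gamma_i>1$. Up to a bounded function of $\mathsf p$, the $k$-th term is
\begin{equation}\label{form}
\iiint\widehat\phi_k(\kappa_2-\kappa_1)\bigl\langle\cK(\kappa_1,\kappa_2)F_1(\mathsf p,\kappa_1),F_2(\mathsf p,\kappa_2)\bigr\rangle_{L^2(d\rho d\varphi)}d\kappa_1d\kappa_2d\mathsf p .
\end{equation}
Here $\cK$ has kernel $|\rho_1\rho_2|^{1/2}\sum_{R\ge R_0}k_R(\sigma)$ for $|\rho_i|\sim\mu_i$, $|\kappa_i|\lesssim c_1\mu_i$, and is zero otherwise.

We claim that $\|\cK(\kappa_1,\kappa_2)\|\lesssim1$. The kernel vanishes unless $-\kappa_2/(\rho_1\rho_2)\sim1$. In that case put
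\[
x=\frac{|\rho_1|\gamma_1}{\mu_1},\quad y=\frac{|\kappa_2|}{2\mu_1|\rho_2|\gamma_2},\qquad\alpha=x^2(\gamma_1^{-2}-1),\quad\beta=\gamma_2^{-2}-1 .
\]
The maps $|\rho_1|/\mu_1\mapsto x$ and $|\rho_2|/\mu_2\mapsto y$ are diffeomorphisms with uniform bounds. The functions $\alpha,\beta$ extend to $\R$ with $C^2$ norms $O(c_1)$, and $\sigma=\pm2\mu_1|\rho_2|\gamma_2\Sigma$. Moreover,
\[
\sum_{R\ge R_0}k_R(\sigma)=\frac{\mathbf 1_{|\sigma|>1/r_k}}{i\sigma}+O\bigl(r_k\langle r_k\sigma\rangle^{-2}+R_0\bigr).
\]
Lemma \ref{lem:sing} (i) and Schur's test handle the error term, as well as any change of the truncation by a bounded factor. The claim now follows from Lemma \ref{lem:sing} (ii).

Consequently the region $|\kappa_1-\kappa_2|>1/r_k$ contributes $O(1/K)$ to \eqref{form}. So we may restrict both $F_i$ to $|\kappa_i|\sim\mu_1\mu_2$, after which
\begin{equation}\label{Fsum}
\sum_{\mu_1,\mu_2}\|F_i\|^2\lesssim\varepsilon^2,\qquad i=1,2 .
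\end{equation}

\smallskip
\noindent\textit{Step 5: an exceptional set.}
We next remove from $F_1$ the set
\[
\mathcal B_1=\bigl\{\theta_1\le C\mu_2\mu_{\max}^{1/2}/K,\ \ |\rho_1+\kappa_1/\rho_1|\le\mu_2/100\bigr\},
\]
on which $n^1$ and $e^{it\Delta}g$ have almost the same velocity. The symmetric set $\mathcal B_2$ is removed from $F_2$ in the same way.

To estimate the contribution of $\mathcal B_1$, we may assume $|\kappa_1-\kappa_2|\le1/r_k$. Then $\kappa_1,\kappa_2$ equal $-2\rho_1\rho_2$ up to a small relative error. Hence $|\rho_1-2\rho_2|\le|\rho_2|/10$, so that $\mu_1\sim\mu_2=:\mu$ and $|\gamma_1-\gamma_2|\sim\mu$. With $a=\mu^{3/2}/K$ we get $\theta_1\lesssim a$ and $\theta_2\sim\mu^{1/2}$. Therefore
\[
|(\mathsf p+\eta_1)\wedge\omega_1|\lesssim a,\qquad|(\mathsf p+\eta_2)\wedge\omega_1|\gtrsim Ka .
\]
Partition $\Sp^2$ into sets $\Omega$ of diameter about $a$, with centers $e_\Omega$. If $\omega_1\in\Omega$, then $\widehat g$ may be restricted to a cone of aperture $O(a)$ about $e_\Omega$; call the result $g_\Omega$. Also $\widehat f$ may be restricted to $|\xi\wedge e_\Omega|\gtrsim Ka$. After splitting according to the direction of $\xi\wedge e_\Omega$ into $O(1)$ pieces, we have $|\zeta\wedge\omega|\gtrsim Ka$ in \eqref{pos}. So \eqref{pos} holds with the bound $O(1/K)$ for the pair $(h_1\mathbf 1_\Omega,f)$, and with the bound $O(1)$ for $(h_2,g_\Omega)$.

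Return to the original variables and take absolute values. Since $\|\widehat\phi_k\|_{L^1}\lesssim1$, each $R$ contributes at most
\begin{align*}
&C\sum_\Omega R\iint_{|\sigma_1|,|\sigma_2|\lesssim1/R}|\widehat\phi_k(\sigma_2-\sigma_1)|\,\|a_{\sigma_1}f\|\|a_{\sigma_2}g_\Omega\|\,d\sigma_1d\sigma_2\\
&\qquad\lesssim K^{-\frac12}\sum_\Omega\|h_1\mathbf 1_\Omega\|\|g_\Omega\|\lesssim K^{-\frac12}.
\end{align*}

\smallskip
\noindent\textit{Step 6: orthogonality in time.}
Put $H=K/|J_k|\sim K^{-2}r_k^{-1}$. We claim that shifting $\kappa_1,\kappa_2$ in $\cK$ by at most $H$ changes \eqref{form} by $O(\cL K^{-1/2})$. We shift one variable at a time. The two cases are alike, and we consider $\kappa_1$.

Let $\theta_1^*$ be the larger of the values of $\theta_1$ before and after the shift. Then $\sigma$ changes by $O(H(1+\mu_2\theta_2/\theta_1^*))$. Where $\theta_1^*\ge\mu_2\theta_2/K$, this is $O(1/(Kr_k))$. So $k_R(\sigma)$ changes by $O(K^{-1}R\mathbf 1_{|\sigma|\lesssim1/R})$, and Schur's test applies.

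Now suppose $\theta_1^*<\mu_2\theta_2/K$. Since $|\gamma_1-\gamma_2|\lesssim\mu_{\max}$, the first condition in $\mathcal B_1$ holds. As $\mathcal B_1$ has been removed, $|\rho_1+\kappa_1/\rho_1|\gtrsim\mu_2$ before and after the shift. This quantity is comparable to $|\rho_1\partial_{\rho_1}\gamma_1|$. Thus, for both kernels,
\[
|\alpha'|\gtrsim\mu_2,\qquad-CH/\mu_1\le\alpha\le CK^{-2}\mu_2^2\beta_+ .
\]
The part $\alpha>0$ gains a factor $1/K$ in one of the two Schur integrals, by Lemma \ref{lem:sing} (i). The part $\alpha\le0$ has measure $O(H/(\mu_1\mu_2))$ in $x$, and so it gains $RH\lesssim K^{-2}$. This proves the claim.

Let $\vartheta\in\cS(\R^2)$ be a Schwartz function with integral $1$ and Fourier support in $[-\frac12,\frac12]^2$. By the claim, we may replace $\cK$ in \eqref{form} by its convolution in $(\kappa_1,\kappa_2)$ with $|J_k|^2\vartheta(|J_k|\,\cdot)$. The new bilinear form is still bounded on $L^2\times L^2$. It depends only on the restrictions of the functions $\int F_ie^{is\kappa}d\kappa$ to $s\in2J_k$. These intervals have bounded overlap, so the sum over $k$ is $O(\|F_1\|\|F_2\|)$. Together with \eqref{Fsum}, this proves \eqref{goal}. \qed

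\section{Proof of the linear estimate}
\begin{proof}[Proof of Proposition \ref{prop:lin}]
Put $\varepsilon=\max(\|n_1\|,1/\ell)$, $A=A_V$ and $\var(J)=\var_V(J)+|J|/T$. Let $U(J)$ be the unitary propagator across $J$ for the profile equation $i\partial_tf=H_V(t)f$.

We first consider short intervals. The remainder $Z=U-1+iA$ satisfies
\[
Z(J^-\cup J^+)=Z(J^-)+Z(J^+)+(U(J^+)-1)(U(J^-)-1)
\]
for adjacent intervals. So $\zeta(s)=\sup_{\var(J)\le s}\|Z(J)\|$ satisfies
\[
\zeta(2s)\le2\zeta(s)+(s^{1/2}+\zeta(s))^2 ,
\]
and $\zeta(s)\lesssim s$ for $s\le T^{-2}$. Hence $\zeta(s)\lesssim\cL s$ for $s\le\cL^{-3}$. The defect of additivity of $Z+A_V^{(2)}$ is then $O(\cL\var^{3/2})$, which sums geometrically under bisection. For $\var(J)\le\cL^{-3}$ we obtain
\begin{equation}\label{short}
\|U(J)-1\|\lesssim\var(J)^{\frac12},\qquad\|U(J)-1+iA(J)+A_V^{(2)}(J)\|\lesssim\cL\var(J)^{\frac32}.
\end{equation}

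Apply Proposition \ref{prop:second} to $n_1$ and to a partition with $\var\le\cL^{-C}$, where $C=C(q)$ is large. By \eqref{short}, the $q$-th powers of the $q$-variations of a unit solution inside the $I_j$ have sum $O(1)$. It remains to control the solution at the endpoints.

By \eqref{short}, \eqref{bisect} and the hypothesis on $n_2$,
\[
Y_j:=U(I_j)-1=-iA_{n_1}(I_j)+G_j'+G_j'',
\]
where $G',G''$ satisfy \eqref{GG}. There are $O(\ell^{13})$ indices with $\|G_j''\|>\ell^{-10}$. For these we absorb $G_j''$ into $G_j'$, which is harmless because $\|Y_j\|+\|A_{n_1}(I_j)\|\le\cL^{-1}$.

By \eqref{l2} and \eqref{GG}, the indices can be split into $O(\ell^{13})$ blocks with two properties. First, $\sum\|G_j''\|\le\ell^{-10}$ on each block. Second, $\sum_i\|A_{n_1}(J_i)\|^2\le\ell^{-10}$ whenever the $J_i$ are disjoint unions of consecutive $I_j$ in one block.

From now on $J$ denotes an interval of indices, and $Y(J)=\sum_{j\in J}Y_j$. Averaging over signs shows that $\sum_i\|G(J_i)g\|^2\le[G]^2\|g\|^2$ for any family $G$ and disjoint $J_i$. With \eqref{var} we get
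\begin{equation}\label{three}
\sum_{i\le m}\bigl(\|Y(J_i)g\|+\|Y(J_i)^*g\|\bigr)\lesssim\kappa m^{\frac12}\|g\|,
\end{equation}
where
\[
\kappa=\begin{cases}\varepsilon+\ell\varepsilon^2&\text{in general},\\ \varepsilon&\text{if each $J_i$ lies in some block},\\ \varepsilon^2&\text{if all $J_i$ lie in the same block}.\end{cases}
\]
In the second case we used $\sum_i\|G''(J_i)\|\lesssim\min(m\ell^{-10},\ell^3)$.

Let $v,v'$ be $m$-step and $m'$-step sequences. Applying \eqref{three} on each step of the one with fewer steps, we find
\[
\Bigl|\sum_j\langle Y_jv_j,v'_j\rangle\Bigr|\lesssim\kappa(mm')^{\frac12}.
\]
We can take $\kappa=\varepsilon$ if every step of one of the sequences lies in a block. If this holds for both, we can take $\kappa=\varepsilon^2$, by summing over the blocks with the Cauchy--Schwarz inequality.

Let $f_j$ be the profile of a unit solution at $\inf I_j$, so that $f_{j+1}-f_j=Y_jf_j$. Let $b$ be the least constant such that
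\[
\sum_{i\le m}\Bigl\|\sum_{j\in J_i}Y_jf_j\Bigr\|\le bm^{\frac12}
\]
for all $m$ and all disjoint $J_i$. Define $b'$ in the same way, using only intervals contained in a block. Write $f=f_1+(f^*-f_1)+(f-f^*)$, with $f^*$ as in Lemma \ref{lem:stop}. That lemma splits $f^*-f_1$ into $O(\log\ell)$ terms with constant $b$, since there are only $O(\ell^{13})$ blocks. It splits $f-f^*$ into $O(\ell)$ terms with constant $b'$, whose steps lie in blocks. By duality,
\begin{align*}
b'&\lesssim\varepsilon(1+b\log\ell)+\varepsilon^2\ell\,b',\\
b&\lesssim(\varepsilon+\ell\varepsilon^2)(1+b\log\ell)+\varepsilon\ell\,b' .
\end{align*}
Recall that $\varepsilon^2\ell\log\ell\le c$. If $c$ is small, the first inequality gives $b'\lesssim\varepsilon(1+b\log\ell)$. The second then gives $b\lesssim(\varepsilon+\ell\varepsilon^2)(1+b\log\ell)$, and hence $b\lesssim1$. Since $q>2$, the sequence $(f_j)$ has $q$-variation $O(1)$, which proves \eqref{adm}.
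\end{proof}

\end{document}
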